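# THE EXISTENCE OF A CARTAN SUBALGEBRA IS NOT A LOCAL PROPERTY

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an increasing sequence of group measure space II₁ factors whose inductive limit has no Cartan subalgebra. We also prove that the separable II₁ factors which have a Cartan subalgebra form a complete analytic, hence non-Borel, set, so that they admit no local characterization. This settles two problems of S. Popa in the negative. The existence of a Cartan subalgebra is moreover not preserved by inclusions of index two, and does not pass from $M\bar\otimes R$ to $M$. The proofs rest on a spectral gap rigidity theorem for Cartan subalgebras of the hyperfinite II₁ factor $R$, modelled on A. Ioana's cocycle superrigidity theorem for profinite actions.

## §0. Introduction.

A maximal abelian subalgebra $A$ of a II₁ factor $M$ is a *Cartan subalgebra* if its normalizer $\mathcal N_M(A)$ generates $M$. The basic example is $L^\infty(X)$ inside the *group measure space factor* $L^\infty(X)\rtimes G$ of a free ergodic probability measure preserving (p.m.p.) action. By [FM], a separable II₁ factor has a Cartan subalgebra exactly when it comes from a measured equivalence relation with a 2-cocycle. It is therefore a basic problem to recognize such factors from the algebra alone.

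Many properties of II₁ factors can be recognized *locally*, by approximation conditions on finitely many elements at a time. Hyperfiniteness, property Gamma and the McDuff property are of this kind. In [P3], Popa found a local characterization of the factors with an s-MASA, a class which contains all factors with a Cartan subalgebra, and showed that this class is closed under inductive limits. He singled out as the most pressing open problem in this direction that of finding an intrinsic, local characterization of the factors with a Cartan subalgebra. He also raised the question whether they are closed under inductive limits (see the introduction of [P3]).

The purpose of this paper is to show that both problems have a negative answer. Let $\mathcal T$ be the set of non-empty finite sequences of natural numbers. A set $S\subset\mathcal T$ is a *bar* if every infinite sequence of natural numbers has an initial segment in $S$.

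**Theorem A.** *There are a separable II₁ factor $M$ and irreducible subfactors $M_S\subset M$, $S\subset\mathcal T$, with the following properties.*

1. *$M_S$ increases with $S$, and $S\mapsto E_{M_S}(x)$ is $\|\cdot\|_2$-continuous on $2^{\mathcal T}$ for every $x\in M$.*
2. *If $S$ is not a bar, then $M_S$ is a group measure space factor.*
3. *If $S$ is a bar, then $M_S$ has no Cartan subalgebra.*

We give the set of von Neumann algebras on a separable Hilbert space the Effros Borel structure ([E]).

**Corollary B (Failure of locality).**

1. *There is an increasing sequence of group measure space factors whose inductive limit has no Cartan subalgebra.*
2. *The set of II₁ factors with a Cartan subalgebra is complete analytic. No Borel subset of it contains all group measure space factors.*

Popa's first problem is informal, but part (2) applies to a very wide interpretation of it. Every sentence of the continuous infinitary logic $L_{\omega_1,\omega}$ defines a Borel set of factors, since its quantifiers may be restricted to a Borel choice of dense sequences. Thus no such sentence, however many quantifiers it alternates, characterizes the existence of a Cartan subalgebra or of a group measure space decomposition.

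Two further permanence properties fail as well. Throughout, $R$ is the hyperfinite II₁ factor.

**Theorem C.**

1. *There are inclusions $N\subset M\subset N_1$ of II₁ factors, both of index two, such that $N$ and $N_1$ are group measure space factors and $M$ has no Cartan subalgebra.*
2. *There is a separable II₁ factor $M$ with no Cartan subalgebra such that $M\bar\otimes R$ has one.*

Let us recall the earlier work. Voiculescu proved that the free group factors have no Cartan subalgebra ([Vo]). Ozawa and Popa ([OP1]), and then Popa and Vaes ([PV]), developed methods which locate all regular amenable subalgebras of a crossed product by a free group. Krogager and Vaes found factors with an s-MASA and no Cartan subalgebra ([KV2]); these are strongly solid. Our factors, in contrast, all contain the regular amenable subalgebra $L^\infty(Y)\bar\otimes R$, and the difficulty is to exclude the Cartan subalgebras lying inside it. For certain other factors with a large regular amenable subalgebra, Krogager and Vaes determined the group measure space decompositions ([KV1]), by a method which does not apply to general Cartan subalgebras. Speelman and Vaes ([SV]) and Spaas ([Sp]) studied the descriptive complexity of *conjugacy* of Cartan subalgebras. Closest to our setting, Spaas described the Cartan subalgebras of $(L^\infty(Y)\rtimes\mathbb F_n)\bar\otimes R$ as fields of Cartan subalgebras of $R$ whose unitary conjugacy class is constant along orbits.

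Our main tool says that spectral gap makes such a field trivial. We write $D\sim D'$ if $D$ and $D'$ are unitarily conjugate.

**Theorem D (Rigidity of fields of Cartan subalgebras).** *Let $\Lambda\curvearrowright(Y,\mu)$ be a p.m.p. action with spectral gap. Let $(D_y)_{y\in Y}$ be a measurable field of Cartan subalgebras of $R$ with $D_{gy}\sim D_y$ for all $g\in\Lambda$ and a.e. $y$. Then there is a Cartan subalgebra $D\subset R$ with $D_y\sim D$ for a.e. $y$.*

The idea comes from Ioana's proof of cocycle superrigidity for a profinite action on $X=\varprojlim X_n$ ([I, §3]). There, the normalized indicator functions of the sets $X\times_{X_n}X$ are almost invariant vectors, whatever the cocycle. Property (T) makes the almost invariance uniform, and a uniform estimate forces the cocycle to untwist on a small piece of $X$. We replace $L^\infty(X_n)$ by a matrix algebra far out in $R$, and project the corresponding diagonal density onto $D\bar\otimes D^{op}$, much as in the proof of weak compactness in [OP1]. The resulting vectors asymptotically ignore unitary conjugation, and they keep non-conjugate Cartan subalgebras a definite distance apart.

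It follows that if a property (T) group acts profinitely on $R$ and preserves the conjugacy class of $D$, then so does its closure. For a suitable action, this forces $D$ to choose one of two bases at almost every site of an infinite tensor product. Further automorphisms impose equations on these choices, and the equations can encode whether $S$ is a bar.

Section 1 collects facts about Cartan subalgebras, and Section 2 proves Theorem D. Section 3 reduces the existence problem for our factors to a fixed point problem in $R$, which is studied in Section 4. Theorem A is proved in Section 5, and Corollary B and Theorem C in Section 6.

## §1. Cartan subalgebras.

*Conventions.* Von Neumann algebras carry a faithful normal tracial state $\tau$ and, apart from ultrapowers, are separable. Subalgebras are unital, and $E_P$ is the trace preserving conditional expectation onto $P$. For $\theta\in\operatorname{Aut}(R)$, a Cartan subalgebra $D\subset R$ is **$\theta$-stable** if $\theta(D)\sim D$. For fixed $D$, these $\theta$ form a group. A field $(D_y)$ is **measurable** if $y\mapsto E_{D_y}(x)$ is measurable for all $x\in R$.

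**1.1. Known results.** We use the following theorems.

(a) ([P2, Theorem 2.1 and Corollary 2.3].) For $P,Q\subset M$, the following conditions are equivalent, and are written $P\prec Q$.

- $L^2M$ contains a non-zero $P$-$Q$-bimodule of finite right $Q$-dimension.
- There are projections $p\in P$, $q\in Q$, a normal unital $*$-homomorphism $\psi:pPp\to qQq$ and a non-zero partial isometry $v\in pMq$ with $xv=v\psi(x)$ for $x\in pPp$.
- There is no sequence of unitaries $a_n\in P$ with $\|E_Q(xa_ny)\|_2\to0$ for all $x,y\in M$.

(b) ([P1, Theorem A.1].) If $A,A'$ are Cartan subalgebras of a II₁ factor and $A\prec A'$, then $A\sim A'$.

(c) ([Va, Lemma 3.5].) If $P\prec Q$, then $Q'\cap M\prec P'\cap M$.

(d) ([CFW].) Every Cartan inclusion $D\subset R$ is isomorphic to the infinite tensor product of the diagonal inclusion $\mathbb C^2\subset\mathbb M_2$.

(e) ([PV, Theorem 1.6].) Let $M=B\rtimes\mathbb F_r$ be a tracial crossed product by a free group, $2\le r\le\infty$. Then $A\prec B$ for every amenable subalgebra $A$ with $\mathcal N_M(A)''=M$.

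**1.2. Lemma.** *Let $D\subset R$ be a Cartan subalgebra and $(x_n)$ a bounded central sequence in $R$. Then $(E_D(x_n))$ is central. If $D$ is $\theta$-stable, then $\|E_D(\theta(x_n))\|_2-\|E_D(x_n)\|_2\to0$.*

*Proof.* For $w\in\mathcal N_R(D)$ we have $wE_D(x_n)w^*=E_D(wx_nw^*)$. Such $w$ span a $\|\cdot\|_2$-dense subspace, which gives the first assertion. If $\theta^{-1}(D)=uDu^*$, then $\|E_D(\theta(x_n))\|_2=\|E_D(u^*x_nu)\|_2$, which gives the second. ∎

The next lemma is a standard patching argument.

**1.3. Lemma.** *Let $A$ be a Cartan subalgebra of a II₁ factor $M$. Let $Z\subset M$ be abelian, with $\mathcal N_M(Z)''=M$ and $Z\prec A$. Then $u^*Zu\subset A$ for some unitary $u\in M$.*

*Proof.* Call a partial isometry $v$ *good* if $vv^*\in Z'\cap M$ and $v^*Zv\subset A$.

Suppose that $q\in A$ is a projection, $\psi:Z\to Aq$ is a normal unital $*$-homomorphism, and $0\ne y\in Mq$ satisfies $xy=y\psi(x)$ for $x\in Z$. We claim that some good partial isometry has the same left support as $y$. The polar part $v_0$ of $y$ satisfies the same relation. Hence $v_0v_0^*\in Z'\cap M$, and $v_0^*v_0$ lies in $P=\psi(Z)'\cap qMq$. The algebra $Aq$ is maximal abelian in $P$. In a finite von Neumann algebra, every projection is equivalent to one in a given maximal abelian subalgebra ([Kad]). So there is $w\in P$ with $ww^*=v_0^*v_0$ and $w^*w\in A$, and $v_0w$ is good. In particular, 1.1(a) provides a non-zero good $v_1$.

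Take a maximal family of non-zero good partial isometries with orthogonal left supports and orthogonal right supports. Its sum $u$ is good. Suppose that $p=1-uu^*\neq0$. Since $\mathcal N_M(Z)$ generates the factor $M$, there is $w\in\mathcal N_M(Z)$ with $pwv_1\ne0$. The partial isometry $wv_1$ is good, so the claim applies to $y=pwv_1$. It gives a non-zero good $v_2$ with $v_2v_2^*\le p$. Likewise, there is $w'\in\mathcal N_M(A)$ such that the projection $e=v_2^*v_2\,w'(1-u^*u)w'^*\in A$ is non-zero. Then $v_2ew'$ is good and can be added to the family, a contradiction. ∎

## §2. A criterion for conjugating Cartan subalgebras.

Write $R=\bigotimes_{n\ge1}\mathbb M_2$. For $k<l$, let $R_{k,l}$ be generated by the tensor factors with $k<n\le l$. For $x\in R$ put $\bar x=(x^*)^{op}\in R^{op}$. Let $\mathcal B_{k,l}$ be an orthonormal basis of $R_{k,l}$, and define
$$\zeta_{k,l}=\sum_{b\in\mathcal B_{k,l}}b\otimes\bar b\in R\bar\otimes R^{op}.$$
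In terms of $d\times d$ matrix units for $R_{k,l}$, we have $\zeta_{k,l}=d\sum e_{ij}\otimes\bar e_{ij}$, which is $d^2$ times a projection. So $\zeta_{k,l}$ is a **density**, by which we mean a positive element $\rho$ with $(\mathrm{id}\otimes\tau)(\rho)=1$ and $(\tau\otimes\mathrm{id})(\rho)=1$. With $L^\infty(X_n)$ in place of $R_{k,l}$, the same formula gives the square of the diagonal vector used in [I].

For a Cartan subalgebra $D\subset R$, define the density
$$\rho_{k,l}(D)=E_{D\bar\otimes D^{op}}(\zeta_{k,l})=\sum_{b\in\mathcal B_{k,l}}E_D(b)\otimes\overline{E_D(b)}.$$
For $x\in R$ we have
$$\tau\big(\rho_{k,l}(D)(x\otimes\bar x)\big)=\sum_b|\tau(bE_D(x))|^2=\|E_{R_{k,l}}(E_D(x))\|_2^2.\tag{2.a}$$

**2.1. Proposition.** *Let $D,D'$ be Cartan subalgebras of $R$.*

1. *If $D\sim D'$, then $\lim_k\sup_{l>k}\|\rho_{k,l}(D)-\rho_{k,l}(D')\|_1=0$.*
2. *If $D\not\sim D'$, then $\liminf_l\|\rho_{k,l}(D)-\rho_{k,l}(D')\|_1\ge1$ for every $k$.*

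*Proof.* (1). If $\rho$ is a density, then $\|(x\otimes1)\rho\|_1\le\|(x\otimes1)\rho^{1/2}\|_2=\|x\|_2$. Hence $\|[x\otimes1,\rho]\|_1\le2\|x\|_2$, and similarly for $1\otimes\bar x$.

Call a family of densities $(\rho_{k,l})$ *central* if, for all $x\in R$,
$$\lim_k\sup_{l>k}\big(\|[x\otimes1,\rho_{k,l}]\|_1+\|[1\otimes\bar x,\rho_{k,l}]\|_1\big)=0.$$
By the preceding estimate, it suffices to check this on a set with $\|\cdot\|_2$-dense span. Taking $x\in\bigcup_kR_{0,k}$ shows that $(\zeta_{k,l})$ is central. For $x\in\mathcal N_R(D)$, conjugation by $x\otimes1$ or by $1\otimes\bar x$ commutes with the $\|\cdot\|_1$-contraction $E_{D\bar\otimes D^{op}}$. Thus $(\rho_{k,l}(D))$ is central as well.

If $D'=uDu^*$ and $w=u\otimes\bar u$, then $\rho_{k,l}(D')=wE_{D\bar\otimes D^{op}}(w^*\zeta_{k,l}w)w^*$. Therefore
$$\|\rho_{k,l}(D')-\rho_{k,l}(D)\|_1\le\|[w,\zeta_{k,l}]\|_1+\|[w,\rho_{k,l}(D)]\|_1,$$
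and (1) follows.

(2). Fix $k$ and $\varepsilon>0$. Choose a tensor decomposition of $D\subset R$ as in 1.1(d), and let $D_r\subset D$ be generated by the factors after the $r$-th. The unitary group of $R_{0,k}$ is compact. So, for large $r$, it is uniformly close in $\|\cdot\|_2$ to the product of the first $r$ matrix factors, which commutes with $D_r$. Averaging over this group, we find $r$ such that
$$\|E_{R_{0,k}'\cap R}(a)\|_2^2>1-\varepsilon\quad\text{for all unitaries }a\in D_r.$$

We have $D_r\not\prec D'$. Otherwise, since $D=\mathbb C^{2^r}\otimes D_r$, a $D_r$-$D'$-bimodule of finite right dimension would generate a $D$-$D'$-bimodule of finite right dimension, contradicting 1.1(b). By the last condition in 1.1(a), there is a unitary $a\in D_r$ with $\|E_{D'}(a)\|_2^2<\varepsilon$.

Now test both densities against $a\otimes\bar a$. By (2.a), the value for $D'$ is less than $\varepsilon$ for all $l$. The value for $D$ tends to $\|E_{R_{0,k}'\cap R}(a)\|_2^2>1-\varepsilon$ as $l\to\infty$. Since $\varepsilon$ is arbitrary, (2) follows. ∎

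A p.m.p. action $\Lambda\curvearrowright(Y,\mu)$ has **spectral gap** if there are a finite set $F\subset\Lambda$ and $\kappa>0$ such that
$$\iint\|\xi(y)-\xi(y')\|^2\,d\mu(y)\,d\mu(y')\le\kappa\sum_{g\in F}\int\|\xi(gy)-\xi(y)\|^2\,d\mu(y)\tag{2.b}$$
for all $\xi\in L^2(Y)$. Summing over coordinates extends (2.b) to Hilbert space valued $\xi$. Ergodic actions of property (T) groups have spectral gap. So does the restriction of a Bernoulli action to a non-amenable subgroup.

*Proof of Theorem D.* Put $\xi_{k,l}(y)=\rho_{k,l}(D_y)^{1/2}$, a unit vector in $L^2(R\bar\otimes R^{op})$. For densities $\rho,\rho'$, the Powers–Størmer and Cauchy–Schwarz inequalities give
$$\|\rho^{1/2}-\rho'^{1/2}\|_2^2\le\|\rho-\rho'\|_1\le2\|\rho^{1/2}-\rho'^{1/2}\|_2.$$
In particular, $\xi_{k,l}$ is measurable. By 2.1(1) and dominated convergence, the right side of (2.b) for $\xi=\xi_{k,l}$ is at most $\varepsilon_k$, where $\varepsilon_k\to0$ does not depend on $l$. Set
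$$\Delta_k(y,y')=\liminf_l\|\xi_{k,l}(y)-\xi_{k,l}(y')\|_2^2.$$
Fatou's lemma gives $\iint\Delta_k\le\varepsilon_k$, so $\inf_k\Delta_k=0$ a.e. On the other hand, if $D_y\not\sim D_{y'}$, then $\Delta_k(y,y')\ge1/4$ for all $k$, by 2.1(2). Thus $D_y\sim D_{y'}$ for a.e. $(y,y')$, and Fubini's theorem finishes the proof. ∎

**2.2. Corollary.** *Let $\beta$ be a continuous action of a compact metrizable group $K$ on $R$. Let $G$ be a countable dense subgroup of $K$ with property (T). If a Cartan subalgebra $D\subset R$ is $\beta_g$-stable for all $g\in G$, then it is $\beta_z$-stable for all $z\in K$.*

*Proof.* The field $D_z=\beta_z(D)$ satisfies $D_{zg}\sim D_z$ for $g\in G$. The right translation action of $G$ on $K$ is ergodic, so it has spectral gap. By Theorem D, the $D_z$ with $z$ in some conull set $K_0$ are all conjugate. Given $z\in K$, choose $z'\in K_0$ with $z'z\in K_0$. Then $\beta_{z'z}(D)\sim\beta_{z'}(D)$, hence $\beta_z(D)\sim D$. ∎

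## §3. Crossed products.

Let $\Gamma$ be a free group of rank $2\le r\le\infty$, and let $\Gamma\curvearrowright(Y,\mu)$ be a free p.m.p. action. Let $c:\Gamma\times Y\to\operatorname{Aut}(R)$ be a measurable cocycle. Assume that **$c$ is trivial on a subgroup $\Lambda$ which acts on $Y$ with spectral gap**. Put
$$Z=L^\infty(Y),\qquad B=Z\bar\otimes R,\qquad(\sigma_gb)(gy)=c(g,y)(b(y)),\qquad M=B\rtimes_\sigma\Gamma,$$
and denote the canonical unitaries by $u_g$. Freeness gives $Z'\cap M=B$, hence $B'\cap M=Z$. Since $\Lambda$ is ergodic, $M$ is a II₁ factor.

If a Cartan subalgebra $D\subset R$ is globally invariant under all $c(g,y)$, then $Z\bar\otimes D$ is clearly a Cartan subalgebra of $M$. We need a converse. The first two parts of its proof follow [Sp, Theorem A], which treats the trivial cocycle.

**3.1. Theorem.** *If $M$ has a Cartan subalgebra, then some Cartan subalgebra $D\subset R$ is $c(g,y)$-stable for all $g\in\Gamma$ and a.e. $y\in Y$.*

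*Proof.* Let $A\subset M$ be a Cartan subalgebra.

*Part 1. We may assume that $Z\subset A\subset B$.*

By 1.1(e) we have $A\prec B$, so $Z\prec A$ by 1.1(c). By Lemma 1.3, we may assume after a unitary conjugation that $Z\subset A$. Then $A\subset Z'\cap M=B$. □

Disintegrate $A=\int^\oplus A_y\,d\mu(y)$. This is a measurable field of maximal abelian subalgebras of $R$, and $\sigma_g(A)_{gy}=c(g,y)(A_y)$.

*Part 2. For a.e. $y$, $A_y$ is a Cartan subalgebra, and $A_{gy}\sim c(g,y)(A_y)$ for all $g$.*

Fix $g\in\Gamma$. For $w\in\mathcal N_M(A)$, put $b=E_B(wu_g^*)$. Then $ab=b\,\sigma_g(w^*aw)$ for all $a\in A$. It follows that $bb^*\in A$ and $b^*b\in\sigma_g(A)$, and that the polar part $v$ of $b$ satisfies $v^*Av=\sigma_g(A)v^*v$. Thus, for a.e. $y$,
$$v(y)v(y)^*\in A_y,\qquad |b(y)|\in\sigma_g(A)_y,\qquad v(y)^*A_yv(y)=\sigma_g(A)_y\,v(y)^*v(y).$$

Let $w$ run over a countable dense subset of $\mathcal N_M(A)$. The resulting elements $b$ span a dense subspace of $L^2B$. So, for a.e. $y$, the $b(y)$ span a dense subspace of $L^2R$.

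When $g=e$, each $v(y)$ is a normalizing partial isometry of $A_y$, and therefore $b(y)\in\mathcal N_R(A_y)''$. Hence $A_y$ is a Cartan subalgebra. For general $g$, some $v(y)$ is non-zero, so $A_y\prec\sigma_g(A)_y$. Now apply 1.1(b). □

*Part 3. Conclusion.*

For $g\in\Lambda$, Part 2 gives $A_{gy}\sim A_y$ a.e. By Theorem D, there is $D$ with $A_y\sim D$ a.e. Part 2 then gives $c(g,y)(D)\sim D$ for all $g$ and a.e. $y$. ∎

## §4. Product actions of profinite groups.

Let $I$ be a countably infinite set. Let $N_i\neq\mathbb C$, $i\in I$, be matrix algebras, and let $K_i\subset\mathcal U(N_i)$ be finite groups. The group $K=\prod K_i$ acts on $R=\bigotimes N_i$ by $\beta_z=\bigotimes\operatorname{Ad}z_i$. In this section, **$D\subset R$ is a Cartan subalgebra which is $\beta_z$-stable for all $z\in K$**. We write $i\to\infty$ when $i$ leaves every finite subset of $I$. Put
$$\delta(D_1,D_2)=\sup_{\|x\|\le1}\|E_{D_1}(x)-E_{D_2}(x)\|_2.$$

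**4.1. Lemma.** *$\delta(\beta_z(D),D)\to0$ as $z\to e$.*

*Proof.* Let $(w_m)$ be dense in $\mathcal U(R)$, and let $\varepsilon>0$. The sets $\{z:\delta(\beta_z(D),w_mDw_m^*)\le\varepsilon\}$ are closed. They cover $K$, because $\delta(uDu^*,wDw^*)\le4\|u-w\|_2$. By Baire's theorem, one of them has an interior point $z_0$. For $z$ near $e$ we get $\delta(\beta_z(D),D)=\delta(\beta_{z_0z}(D),\beta_{z_0}(D))\le2\varepsilon$. ∎

For a group $H$ of unitaries in a matrix algebra $N$, define
$$\operatorname{def}(H,N)=1-\max\{\tau(p):p\text{ is a minimal projection of }H'\cap N\}.$$
This is the relative codimension of a largest irreducible subrepresentation of $H$.

Let $Q$ be a matrix algebra and $H\subset\mathcal U(Q)$ a group. Let $\iota_i:Q\to N_i$ be unital embeddings with $\iota_i(H)\subset K_i$. Call a subfactor $P\subset Q$ **isolated** if
$$\operatorname{def}\big(K_i\cap\iota_i(P)',\ N_i\cap\iota_i(P)'\big)\to0\quad\text{as }i\to\infty.$$

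**4.2. Proposition.** *Assume that $\sum_i\operatorname{def}(K_i,N_i)<\infty$ and that $Q$ is isolated. For every free ultrafilter $\omega$ on $I$, there is an abelian subalgebra $C\subset Q$ such that:*

1. *$\lim_{i\to\omega}\|E_D(\iota_i(x))-\iota_i(E_C(x))\|_2=0$ for all $x\in Q$;*
2. *$E_C(P)\subset P$ for every isolated $P\subset Q$;*
3. *$hCh^*=C$, and $E_C(h)$ is a partial isometry, for all $h\in H$.*

*Proof.* Let $P$ be isolated, let $x\in P$ with $\|x\|\le1$, and put $x_i=E_D(\iota_i(x))$.

*Claim.* The $\|\cdot\|_2$-distance from $x_i$ to $\iota_i(P)$ tends to $0$.

*Proof of Claim.* Let $0<\varepsilon<1/2$. Choose a finite set $I_0\subset I$ such that $\sum_{j\notin I_0}\operatorname{def}(K_j,N_j)<\varepsilon^2$, and such that $\delta(\beta_z(D),D)<\varepsilon$ whenever $z$ is trivial on $I_0$. For $i\notin I_0$, the group
$$K^{(i)}=(K_i\cap\iota_i(P)')\times\prod_{j\notin I_0\cup\{i\}}K_j$$
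fixes $\iota_i(x)$. So, for $z\in K^{(i)}$, the element $\beta_z(x_i)=E_{\beta_z(D)}(\iota_i(x))$ is within $\varepsilon$ of $x_i$. By Lemma 1.2, for large $i$, conjugation by any unitary of $\bigotimes_{j\in I_0}N_j$ also moves $x_i$ by at most $\varepsilon$.

Averaging over both groups gives a contraction $x_i'$ with $\|x_i'-x_i\|_2\le2\varepsilon$. It lies in $\iota_i(P)\otimes P_i$, where $P_i$ is the tensor product of the following algebras:

- the commutant of $K_i\cap\iota_i(P)'$ in $N_i\cap\iota_i(P)'$;
- the algebras $K_j'\cap N_j$ for $j\notin I_0\cup\{i\}$.

Take the tensor product of a largest minimal projection from each of them. For large $i$, this is a minimal projection $p\in P_i$ with $\tau(p)\ge1-2\varepsilon^2$. Then $px_i'p=x_i''p$ for a contraction $x_i''\in\iota_i(P)$, and $\|x_i'-x_i''\|_2\le3\|1-p\|_2\le5\varepsilon$. □

Embed $Q$ in $R^\omega$ by $(\iota_i)$. Write $E=E_{D^\omega}$ and $C=Q\cap D^\omega$. By the claim, $E(P)\subset P$ for every isolated $P$. In particular $E(Q)\subset Q$, so $E|_Q=E_C$. This proves (1) and (2).

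Let $h\in H$. Then $\operatorname{Ad}\iota_i(h)=\beta_{z(i)}$, where $z(i)\to e$ in $K$. By Lemma 4.1, $h$ normalizes $D^\omega$, and hence $C$. For $a\in D^\omega$ we have $E(h)a=E(ha)=hah^*E(h)$. So $p=h^*E(h)$ commutes with $D^\omega$, which is maximal abelian in $R^\omega$. Thus
$$p=E(p)=E(h)^*E(h)=p^*p.$$
Therefore $E(h)^*E(h)$ is a projection. ∎

## §5. Proof of Theorem A.

**5.1. The action on $R$.** Let $\mathbb F=\mathbb Z/2\mathbb Z$. On $\ell^2(\mathbb F^n)$ consider the unitaries
$$U_a\delta_x=\delta_{x+a},\qquad V_b\delta_x=(-1)^{b\cdot x}\delta_x\qquad(a,b\in\mathbb F^n).$$
The products $U_aV_b$ form an orthonormal basis of $\mathbb B(\ell^2(\mathbb F^n))=\mathbb M_2^{\otimes n}$. We abbreviate $U_k=U_{e_k}$ and $V_k=V_{e_k}$; these two generate the $k$-th tensor factor. Non-conjugate Cartan subalgebras arising from such dual families appear in [OP2] and [SV].

View $GL_n(\mathbb F)$ as a group of permutation matrices. Then $hU_ah^*=U_{ha}$ and $hV_bh^*=V_{(h^t)^{-1}b}$. For $n\ge2$, this group is doubly transitive on $\mathbb F^n\setminus\{0\}$, so it has an irreducible subrepresentation of dimension $2^n-2$. Hence
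$$\operatorname{def}(GL_n(\mathbb F),\mathbb M_2^{\otimes n})\le2^{1-n}.\tag{5.a}$$

Let $I=(\mathcal T\cup\{\emptyset\})\times\mathbb N\times\mathbb N$, where $0\in\mathbb N$. Choose distinct integers $n_i\in\{6,9,12,\dots\}$ for $i\in I$. Put $N_i=\mathbb M_2^{\otimes n_i}$ and $K_i=GL_{n_i}(\mathbb F)$, and define $R,K,\beta$ as in Section 4. We write $U_a^i,V_b^i$ for the above unitaries in $N_i\subset R$.

The group $EL_3(\mathbb Z\langle x,y\rangle)$ has property (T) ([EJ]). Each ring $\mathbb M_m(\mathbb F)$ is generated by two elements. So, as in [Kas], this group maps onto $EL_3(\mathbb M_m(\mathbb F))=GL_{3m}(\mathbb F)$ for every $m$. The $K_i$ are pairwise non-isomorphic non-abelian simple groups, so its diagonal image $G\subset K$ is dense. The group $G$ has property (T). Fix a finite generating set $\Sigma$ of $G$.

**5.2. Lemma.** *Let $D\subset R$ be a Cartan subalgebra which is $\beta_g$-stable for all $g\in\Sigma$. Put*
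$$d(i)=\|E_D(U_1^i)\|_2-\|E_D(V_1^i)\|_2.$$
*Then $|d(i)|\to1$ as $i\to\infty$.*

*Proof.* By Corollary 2.2, $D$ is $\beta_z$-stable for all $z\in K$. Let $Q=\mathbb M_2^{\otimes3}$ and $H=GL_3(\mathbb F)$, embedded in each $N_i$ on the first three tensor factors. Let $P_r\subset Q$ be the product of the first $r$ factors. By (5.a), the defects of the $K_i$ are summable, and $P_1$, $P_2$ and $P_3=Q$ are isolated.

Fix $\omega$, and let $C$ be given by Proposition 4.2. The orthogonal projection $E_C$ commutes with $\operatorname{Ad}H$. It therefore preserves every subspace $P_r\cap hP_rh^*$ with $h\in H$.

If $h$ fixes $U_1$ but not $V_1$, then $P_1\cap hP_1h^*=\operatorname{span}\{1,U_1\}$. As $E_C$ preserves the trace, $E_C(U_1)\in\{0,U_1\}$. The same argument applies to $V_1$. By transitivity, there are $\lambda,\nu\in\{0,1\}$ with
$$E_C(U_a)=\lambda U_a,\qquad E_C(V_b)=\nu V_b\qquad(a,b\neq0).$$

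Next take $h$ with $he_1=e_1$, $he_2=e_2+e_3$ and $he_3=e_1+e_3$. Then $hP_2h^*$ is spanned by the $U_aV_b$ with $a\in\langle e_1,e_2+e_3\rangle$ and $b\in\langle e_2,e_1+e_3\rangle$. Hence
$$P_2\cap hP_2h^*=\operatorname{span}\{1,U_1,V_2,U_1V_2\}.$$
Since $E_C$ preserves the first three of these orthogonal lines, it preserves the fourth. If $U_1V_2$ were in $C$, then so would be its $H$-conjugate $U_2V_3$. But these two unitaries anticommute. So $E_C(U_1V_2)=0$.

The transvection $x\mapsto x+x_2e_1$ belongs to $H$, and its matrix is $\frac12(1+U_1+V_2-U_1V_2)$. By 4.2(3), the element $\frac12(1+\lambda U_1+\nu V_2)$ is a partial isometry. This excludes $\lambda=\nu=0$. Since $U_1$ and $V_1$ anticommute, $\lambda=\nu=1$ is excluded too. By 4.2(1), $\lim_{i\to\omega}|d(i)|=|\lambda-\nu|=1$. As $\omega$ is arbitrary, the lemma follows. ∎

**5.3. Rules.** A **rule** is a pair $r=(\mathcal P,\epsilon)$, where $\mathcal P$ is a family of pairwise disjoint two-element subsets of $I$, and $\epsilon=\pm1$. A function $f:I\to\{\pm1\}$ **obeys** $r$ if $f(i)=\epsilon f(j)$ for all but finitely many $\{i,j\}\in\mathcal P$.

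We attach to $r$ an automorphism $\theta_r$ of $R$. For each $\{i,j\}\in\mathcal P$, it exchanges the first tensor factors of $N_i$ and $N_j$ as follows:
$$U_1^i\leftrightarrow U_1^j,\quad V_1^i\leftrightarrow V_1^j\quad\text{if }\epsilon=1;\qquad U_1^i\leftrightarrow V_1^j,\quad V_1^i\leftrightarrow U_1^j\quad\text{if }\epsilon=-1.$$
It is the identity on all other tensor factors.

**5.4. Lemma.** *There are a countable set of rules $\mathcal R_0$ and rules $r_t$, $t\in\mathcal T$, with the following property. For $S\subset\mathcal T$, some $f$ obeys all the rules in $\mathcal R_S=\mathcal R_0\cup\{r_t:t\in S\}$ if and only if $S$ is not a bar.*

*Proof.* For each $t\in\mathcal T\cup\{\emptyset\}$, we require that
$$f(t,m,k)=f(t,m,k+1)\ \text{ for all but finitely many }(m,k),\tag{5.b}$$
$$f(t,m,0)=f(t,m+1,0)\ \text{ for all but finitely many }m.\tag{5.c}$$
Splitting by the parity of $k$, respectively $m$, expresses each requirement by two rules. If they hold, then the limits
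$$\varphi_t(m)=\lim_kf(t,m,k),\qquad\varphi_t(\infty)=\lim_kf(t,k,0)$$
exist. By (5.b), $f(t,m,\cdot)$ is constant for all large $m$. Hence $\varphi_t(m)=\varphi_t(\infty)$ for all large $m$.

Write $tm$ for the sequence $t$ followed by $m$, and consider the equations
$$\varphi_{tm}(0)=\varphi_t(m),\qquad\varphi_{tm}(\infty)=\varphi_t(m+1),\qquad\varphi_\emptyset(0)=-\varphi_\emptyset(\infty).\tag{5.d}$$
Each one compares the limits of $f$ along two sequences in $I$. It is expressed by the rule which pairs their $k$-th terms, for $k\ge1$. Let $\mathcal R_0$ consist of the rules for (5.b), (5.c) and (5.d). Let $r_t$ express $\varphi_t(0)=\varphi_t(\infty)$ in the same way.

Suppose that $f$ obeys $\mathcal R_S$. Call $t$ *active* if $\varphi_t(0)\ne\varphi_t(\infty)$. Then $\emptyset$ is active, and no element of $S$ is active. If $t$ is active, then $\varphi_t(m)\ne\varphi_t(m+1)$ for some $m$, so $tm$ is active. We obtain an infinite sequence all of whose initial segments are active. Thus $S$ is not a bar.

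Conversely, suppose that $\alpha\in\mathbb N^{\mathbb N}$ has no initial segment in $S$. Define $f$ as follows.

- If $t$ is an initial segment of $\alpha$ and the next term of $\alpha$ is $m_0$, put $f(t,m,k)=1$ for $m\le m_0$ and $f(t,m,k)=-1$ for $m>m_0$.
- Otherwise, look at the first position where $t$ and $\alpha$ differ. Put $f(t,\cdot,\cdot)=1$ if $t$ is smaller there, and $f(t,\cdot,\cdot)=-1$ if it is larger.

Then (5.b), (5.c) and (5.d) hold, and only the initial segments of $\alpha$ are active. So $f$ obeys $\mathcal R_S$. ∎

*Proof of Theorem A.* Let $\Gamma$ be the free group on the disjoint union of $\{g_1,g_2\}$, $\Sigma$, $\mathcal R_0$ and $\{r_t:t\in\mathcal T\}$. Define a homomorphism $\pi:\Gamma\to\operatorname{Aut}(R)$ by
$$\pi(g_1)=\pi(g_2)=\mathrm{id},\qquad\pi(g)=\beta_g\ \text{ for }g\in\Sigma,\qquad\pi(r)=\theta_r\ \text{ for each rule }r.$$
Let $\Gamma$ act on $Y=[0,1]^\Gamma$ by the Bernoulli action. Form $M=B\rtimes\Gamma$ as in Section 3, with $c(g,y)=\pi(g)$ and $\Lambda=\langle g_1,g_2\rangle$. Let $\Gamma_S$ be generated by $g_1,g_2$, $\Sigma$ and $\mathcal R_S$, and put
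$$M_S=B\rtimes\Gamma_S.$$
The assumptions of Section 3 hold for every $\Gamma_S$, and $M_S'\cap M\subset Z^\Lambda=\mathbb C$.

*Part 1. Continuity.* Monotonicity is clear. For $b\in B$, the element $E_{M_S}(bu_g)$ is $bu_g$ or $0$, according to whether $S$ contains a certain finite set determined by $g$. This proves (1). □

*Part 2. If $S$ is not a bar, then $M_S$ is a group measure space factor.*

For $f:I\to\{\pm1\}$, let $\mathcal L_f$ be the abelian group generated by all $U_a^i$ with $f(i)=1$ and all $V_b^i$ with $f(i)=-1$. Then $D_f=\mathcal L_f''$ is a Cartan subalgebra of $R$, and $R=D_f\rtimes\mathcal L_{-f}$. Every $\beta_z$ preserves both $\mathcal L_f$ and $\mathcal L_{-f}$.

By Lemma 5.4, choose $f$ obeying $\mathcal R_S$. For $r\in\mathcal R_S$, omit from $\theta_r$ the finitely many exchanges at which $f$ violates $r$. The resulting automorphism preserves $\mathcal L_f$ and $\mathcal L_{-f}$, and it equals $\operatorname{Ad}(w_r)\circ\theta_r$ for some $w_r\in\mathcal U(R)$.

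Replace $u_r$ by $w_ru_r$, and keep the unitaries of the other generators. Since $\Gamma_S$ is free, this defines a representation $g\mapsto u'_g\in\mathcal U(R)u_g$ which normalizes $Z$, $\mathcal L_f$ and $\mathcal L_{-f}$. Thus
$$\mathcal G=\{vu_g':v\in\mathcal L_{-f},\ g\in\Gamma_S\}$$
is a group normalizing $A=Z\bar\otimes D_f$. Together with $A$ it generates $M_S$, and $E_A$ vanishes on $\mathcal G\setminus\{1\}$. So $M_S=A\rtimes\mathcal G$. The action is free because $A$ is maximal abelian, and ergodic because $M_S$ is a factor. □

*Part 3. If $M_S$ has a Cartan subalgebra, then $S$ is not a bar.*

By Theorem 3.1, some Cartan subalgebra $D\subset R$ is $\pi(g)$-stable for all $g\in\Gamma_S$. Let $d$ be as in Lemma 5.2, so that $|d(i)|\to1$. Put $f(i)=1$ if $d(i)\ge0$, and $f(i)=-1$ otherwise.

Let $r=(\mathcal P,\epsilon)\in\mathcal R_S$. Apply Lemma 1.2 to $\theta_r$ and the central sequences $(U_1^i)$ and $(V_1^i)$. It gives $d(i)-\epsilon d(j)\to0$ as $\{i,j\}$ runs through $\mathcal P$. Hence $f$ obeys $r$. By Lemma 5.4, $S$ is not a bar. ∎

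## §6. Applications.

**6.1. Proof of Corollary B.** (1). Let $S_n$ consist of the one-term sequences $(0),\dots,(n)$, and let $S=\bigcup_nS_n$. No $S_n$ is a bar, but $S$ is one. By Theorem A, the $M_{S_n}$ form an increasing sequence of group measure space factors. Their union is dense in $M_S$, which has no Cartan subalgebra.

(2). A II₁ factor $N$ has a Cartan subalgebra if and only if there are unitaries $a,w_1,w_2,\dots\in N$ with
$$\{a\}'\cap N=\{a\}'',\qquad\{w_naw_n^*\}''=\{a\}''\ \text{ for all }n,\qquad\{w_n:n\ge1\}''=N.$$
Generation, commutant and intersection are Borel operations ([E]). So the set of such $N$ is analytic.

If $(x_n)$ is dense in the unit ball of $M$, then $(E_{M_S}(x_n))$ is dense in the unit ball of $M_S$. By Theorem A(1), the map $S\mapsto M_S\subset\mathbb B(L^2M)$ is therefore Borel. A tree $T$ on $\mathbb N$ has an infinite branch if and only if $\mathcal T\setminus T$ is not a bar. The trees with an infinite branch form a complete analytic set ([Ke, Theorem 27.1]). The map $T\mapsto M_{\mathcal T\setminus T}$ sends them to group measure space factors, and sends all other trees to factors with no Cartan subalgebra. Both assertions follow. ∎

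**6.2. Proof of Theorem C(1).** Keep the notation of Section 5. Let $\theta\in\operatorname{Aut}(R)$ exchange $U_a^i$ and $V_a^i$, for all $i$ and $a$. Now let $\Gamma$ be free on $\{g_1,g_2,g_3\}\sqcup\Sigma$. Put $\pi(g_3)=\theta$, and define $\pi$ on the other generators as before. Form $M=B\rtimes\Gamma$ with $Y=[0,1]^\Gamma$.

If $M$ had a Cartan subalgebra, then Theorem 3.1 and Lemma 5.2 would give a $\theta$-stable $D$ with $|d(i)|\to1$. But Lemma 1.2, applied to $\theta$, gives $d(i)\to0$. So $M$ has none.

Let $\Gamma'$ be the subgroup of words with an even exponent sum in $g_3$. Then $N=B\rtimes\Gamma'$ is a subfactor of index two. The automorphisms in $\pi(\Gamma')$ preserve $\mathcal L_f$ and $\mathcal L_{-f}$ for the constant function $f=1$. As in Part 2 of the proof of Theorem A, $N$ is a group measure space factor. So is the basic construction $N_1=\langle M,e_N\rangle\cong\mathbb M_2\otimes N$, which contains $M$ with index two. ∎

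**6.3. Proof of Theorem C(2).** We use a finite group whose representation becomes monomial only after it is doubled. Its construction is adapted from the non-monomial error bases of Klappenecker and Rötteler ([KR]).

On $\ell^2(\mathbb Z/3\mathbb Z)$, let $U\delta_k=\delta_{k+1}$ and $V\delta_k=e^{2\pi\sqrt{-1}k/3}\delta_k$. Let $F$ be the Fourier transform, so that
$$FUF^*=V,\qquad FVF^*=U^*,\qquad F^2\delta_k=\delta_{-k}.$$
Let $\sigma_1,\sigma_2\in\mathbb M_2$ be anticommuting self-adjoint unitaries. In $Q=\mathbb M_3\otimes\mathbb M_3\otimes\mathbb M_2$, let $H$ be the finite group generated by the copies of $U$ and $V$ in the first two tensor factors, together with
$$h_1=F\otimes1\otimes\sigma_1,\qquad h_2=1\otimes F\otimes\sigma_2.$$
Then $H'\cap Q=\mathbb C$. Define $R,K,\beta$ as in Section 4, with $N_i=Q$ and $K_i=H$ for all $i$.

Let $\Gamma$ be free on $g_1,g_2,g_3$, and let it act by the Bernoulli action on $Y=K^\Gamma$ with Haar measure. Define a cocycle by
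$$c(g_1,y)=c(g_2,y)=\mathrm{id},\qquad c(g_3,y)=\beta_{y_e}.$$
Let $M=B\rtimes\Gamma$ be the factor of Section 3.

*Part 1. $M$ has no Cartan subalgebra.*

Otherwise, Theorem 3.1 gives a Cartan subalgebra $D\subset R$ which is $\beta_z$-stable for a.e. $z\in K$. A conull subgroup of $K$ equals $K$, so this holds for all $z$. All the defects vanish, so Proposition 4.2 applies with $\iota_i=\mathrm{id}$. It gives an abelian $C\subset Q$, normalized by $H$, such that $E_C(h)$ is a partial isometry for every $h\in H$.

For a minimal projection $q\in C$, consider the state $\phi(x)=\tau(q(x\otimes1\otimes1))/\tau(q)$ on $\mathbb M_3$. Its modulus is $0$ or $1$ on every $U^aV^b$. The same holds on $F^2$, because $h_1^2=F^2\otimes1\otimes1$. As $\tau(F^2)=1/3$, the state $\phi$ is not the trace. Hence $|\phi|=1$ on at least one of $U$, $UV$, $V$, $UV^*$. Any two of these commute up to a non-trivial scalar, so this happens for exactly one of them.

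Writing $p(x)=|E_C(x\otimes1\otimes1)|^2$, we conclude that
$$s_1=p(U)+p(UV)-p(V)-p(UV^*)$$
is a self-adjoint unitary in $C$. Since $E_C$ commutes with $\operatorname{Ad}H$, the element $s_1$ anticommutes with $h_1$ and commutes with the other generators of $H$. This forces $s_1=\pm1\otimes1\otimes\sigma_2$. The same argument in the second tensor factor gives $1\otimes1\otimes\sigma_1\in C$. This contradicts the commutativity of $C$. □

*Part 2. $M\bar\otimes R$ has a Cartan subalgebra.*

The factor $M\bar\otimes R$ is the crossed product of Section 3 for the cocycle $c\otimes\mathrm{id}$ on $R\bar\otimes R=\bigotimes_i(Q\otimes\mathbb M_2)$. It suffices to find a maximal abelian $\tilde C\subset Q\otimes\mathbb M_2$ normalized by $H\otimes1$. Indeed, $\bigotimes_i\tilde C$ is then a globally invariant Cartan subalgebra of $R\bar\otimes R$.

The unitaries $\sigma_2\otimes\sigma_2$ and $\sigma_1\otimes\sigma_1$ commute. For $\epsilon,\epsilon'=\pm1$, let $q_{\epsilon,\epsilon'}$ be the rank one projection on which they equal $\epsilon$ and $\epsilon'$, respectively. Put $C_1=\{U\}''$, $C_{-1}=\{V\}''$ and
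$$\tilde C=\bigoplus_{\epsilon,\epsilon'}C_\epsilon\otimes C_{\epsilon'}\otimes\mathbb Cq_{\epsilon,\epsilon'}.$$
This algebra is maximal abelian. The copies of $U$ and $V$ normalize each summand. Conjugation by $h_1\otimes1$ maps the $(\epsilon,\epsilon')$ summand onto the $(-\epsilon,\epsilon')$ summand, and conjugation by $h_2\otimes1$ maps it onto the $(\epsilon,-\epsilon')$ summand. Thus $H\otimes1$ normalizes $\tilde C$. ∎

## References

[CFW] A. Connes, J. Feldman, B. Weiss: *An amenable equivalence relation is generated by a single transformation*, Ergodic Theory Dynam. Systems **1** (1981), 431–450.

[E] E. Effros: *The Borel space of von Neumann algebras on a separable Hilbert space*, Pacific J. Math. **15** (1965), 1153–1164.

[EJ] M. Ershov, A. Jaikin-Zapirain: *Property (T) for noncommutative universal lattices*, Invent. Math. **179** (2010), 303–347.

[FM] J. Feldman, C. C. Moore: *Ergodic equivalence relations, cohomology, and von Neumann algebras, II*, Trans. Amer. Math. Soc. **234** (1977), 325–359.

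[I] A. Ioana: *Cocycle superrigidity for profinite actions of property (T) groups*, Duke Math. J. **157** (2011), 337–367; arXiv:0805.2998.

[Kad] R. Kadison: *Diagonalizing matrices*, Amer. J. Math. **106** (1984), 1451–1468.

[Kas] M. Kassabov: *Universal lattices and unbounded rank expanders*, Invent. Math. **170** (2007), 297–326.

[Ke] A. Kechris: *Classical descriptive set theory*, Graduate Texts in Mathematics 156, Springer, 1995.

[KR] A. Klappenecker, M. Rötteler: *On the monomiality of nice error bases*, IEEE Trans. Inform. Theory **51** (2005), 1084–1089.

[KV1] A. S. Krogager, S. Vaes: *A class of II₁ factors with exactly two group measure space decompositions*, J. Math. Pures Appl. **108** (2017); arXiv:1512.06677.

[KV2] A. S. Krogager, S. Vaes: *Thin II₁ factors with no Cartan subalgebras*, Kyoto J. Math. **59** (2019); arXiv:1611.02138.

[OP1] N. Ozawa, S. Popa: *On a class of II₁ factors with at most one Cartan subalgebra*, Ann. of Math. **172** (2010), 713–749.

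[OP2] N. Ozawa, S. Popa: *On a class of II₁ factors with at most one Cartan subalgebra, II*, Amer. J. Math. **132** (2010), 841–866.

[P1] S. Popa: *On a class of type II₁ factors with Betti numbers invariants*, Ann. of Math. **163** (2006), 809–899.

[P2] S. Popa: *Strong rigidity of II₁ factors arising from malleable actions of w-rigid groups, I*, Invent. Math. **165** (2006), 369–408.

[P3] S. Popa: *Constructing MASAs with prescribed properties*, Kyoto J. Math. **59** (2019); arXiv:1610.08945.

[PV] S. Popa, S. Vaes: *Unique Cartan decomposition for II₁ factors arising from arbitrary actions of free groups*, Acta Math. **212** (2014), 141–198.

[Sp] P. Spaas: *Non-classification of Cartan subalgebras for a class of von Neumann algebras*, Adv. Math. **332** (2018); arXiv:1710.10771.

[SV] A. Speelman, S. Vaes: *A class of II₁ factors with many non conjugate Cartan subalgebras*, Adv. Math. **231** (2012); arXiv:1107.1356.

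[Va] S. Vaes: *Explicit computations of all finite index bimodules for a family of II₁ factors*, Ann. Sci. Éc. Norm. Supér. **41** (2008), 743–788.

[Vo] D. Voiculescu: *The analogues of entropy and of Fisher's information measure in free probability theory, III: The absence of Cartan subalgebras*, Geom. Funct. Anal. **6** (1996), 172–199.
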